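\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,enumerate}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\R}{\mathcal R}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\ot}{\mathbin{\overline{\otimes}}}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\qed}{\qquad Q.E.D.\par\medskip}
\newtheorem{Def}{Definition}[section]
\newtheorem{Th}{Theorem}[section]
\newtheorem{Col}{Corollary}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\begin{document}

\begin{center}
{\Large Maximal Injective Subalgebras of $q$-Gaussian Algebras\\[2mm]
and of Free Products}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\noindent{\bf Abstract:} We prove that, for every $-1<q<1$, a field
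operator generates a maximal injective subalgebra of the $q$-Gaussian
algebra $\Gamma_q(H)$. This was known for $|q|<1/9$. More generally, for
any closed subspace $K\subset H$, the algebra $\Gamma_q(K)$ contains every
injective subalgebra of $\Gamma_q(H)$ with which it has diffuse
intersection. The proof extends to $q$-Araki--Woods algebras and to
amalgamated free products, and it needs no normal conditional expectation
onto the injective subalgebra. As a result, a diffuse injective free
component is maximal injective in any free product, and for each
$0\le\lambda\le1$ some factor of type III$_\lambda$ has an abelian maximal
injective subalgebra.

\section{Introduction}

A von Neumann algebra on a Hilbert space $\HH$ is \emph{injective} if there
is a conditional expectation, not necessarily normal, from
$\mathbb B(\HH)$ onto it. Every von Neumann algebra has maximal injective
subalgebras, but it is usually hard to recognize one.

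In [22], S. Popa proved that a generator of a free group factor generates a
maximal injective subalgebra, and so answered a question of R. Kadison.
His method, now called asymptotic orthogonality, was carried further by
L. Ge [15] and, for tensor products of free group factors, by J. Shen [24].
It was later applied to the radial masa [11] and to tracial free products
[18]. Other approaches are due to Boutonnet and Carderi [5] and to Ozawa
[20]. Recent results cover hyperbolic groups [3] and tensor products of
maximal injective subalgebras of separable II$_1$ factors [1]. We address
two questions that these developments leave open.

The first concerns the $q$-Gaussian algebras $\Gamma_q(H)$, $-1<q<1$, of
Bo\.zejko and Speicher [9]. For $q=0$ they are the free group factors, and a
field operator $s(e)$ takes the place of a generator. Is $\{s(e)\}''$
maximal injective for all $q$? Parekh, Shimada and Wen [21] proved this for
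$|q|<1/9$, which is the best range we know of. The general case cannot be
reduced to Popa's theorem by an isomorphism, because $\Gamma_q(H)$ is not a
free group factor when $q\neq0$ and $\dim H=\infty$ [12].

The second concerns algebras without a trace. Houdayer and Ueda [19] showed
that a diffuse injective $\M_1$ is maximal in a free product $\M_1*\M_2$
among those injective subalgebras that are \emph{ranges of faithful normal
conditional expectations}. Boutonnet and Houdayer [6] extended this to
amalgamated free products under the same restriction. The restriction is
vacuous in a finite algebra, but not in type III. Is $\M_1$ maximal among
all injective subalgebras?

The following theorem answers both questions affirmatively. The notation is
recalled in Section 2.

\medskip
\noindent{\bf Theorem } {\em Let $\A\subset\B\subset\M$ be as in one of the
following two cases.
\begin{enumerate}[(a)]
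\item $\M=\Gamma_q(H,U)$ is a $q$-Araki--Woods algebra with $-1<q<1$,
$\B=\Gamma_q(K)$ for a closed subspace $K$ of $U$-fixed vectors, and $\A$
is diffuse. (For trivial $U$, $\M=\Gamma_q(H)$ and $K$ is arbitrary.)
\item $\M=\M_1*_\D\M_2$ is an amalgamated free product of $\sigma$-finite
algebras and $\B=\M_1$. The algebra $\A$ lies in the centralizer of a
faithful normal state of $\M_1$, and it contains a net of unitaries
$u_\iota$ with $E_\D(bu_\iota b')\to0$ strongly for all $b,b'\in\M_1$.
\end{enumerate}
Let $\N$ be any $\sigma$-finite von Neumann algebra. Then every injective
von Neumann subalgebra of $\N\ot\M$ that contains $1\otimes\A$ is contained
in $\N\ot\B$.}
\medskip

The last condition in (b) is the usual way of saying that no corner of $\A$
embeds into $\D$. By passing to infinite tensor products, as Shen did, we
obtain abelian maximal injective subalgebras in factors of every type
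III$_\lambda$. The type III form of Kadison's question, whether each
self-adjoint operator lies in an injective subfactor, therefore has a
negative answer.

Our starting point is the counting step in [22, Lemma 2.1] and [24, Lemma
3.2]. There, far-apart powers of the generator move a given set of words to
pairwise disjoint sets, and one averages over these translates. In [24] a
coefficient algebra is carried along so that tensor products can be reached,
and we do the same with $\N$. In the $q$-Fock space distinct words are not
orthogonal, and [21] works with a Riesz basis constructed for small $q$. We
use no basis. The set of words is replaced by the range of a creation
operator, and we show that its translates are almost orthogonal in operator
norm. Averaging in norm goes back to Powers [23] and was brought to this
subject in [5]. The projection that we use for free products is of the kind
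used in [20] and [6].

We also change the final step. Instead of central sequences or a hypertrace,
we use the continuity of multiplication by the commutant for the minimal
tensor norm. The norm estimate is then needed only on the side of the
commutant, where we are free to choose algebraic elements. The element of
the injective algebra is never approximated, and this is why no normal
expectation is required.

Section 2 contains the background and a criterion for an injective
subalgebra to lie in $\B$. The norm estimates are proved in Section 3. The
theorem and its consequences are proved in Section 4.

\section{Preliminaries}

Subalgebras are unital, inner products are linear in the first variable,
and tensor products of operators carry the minimal norm. We refer to [25]
for modular theory. The following property of injective algebras is due to
Connes [13] and Effros--Lance [14]; see [10, Sections 3.8 and 9.3] for the
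general case.

\begin{lemma}
Let $\R\subset\mathbb B(\HH)$ be an injective von Neumann algebra. Then
$\|\sum_jx_jx_j'\|\le\|\sum_jx_j\otimes x_j'\|$ for all finite families
$x_j\in\R$ and $x_j'\in\R'$.
\end{lemma}

\begin{Def}
Let $\A\subset\M$ be von Neumann algebras. An element $y\in\M$ is
\emph{dispersed by} $\A$ if there is a constant $C$ with the following
property. For every $k\ge1$ and every $\sigma$-weak neighborhood
$\mathcal V$ of $y$, there are unitaries $u_1,\dots,u_k\in\A$ and elements
$y_1,\dots,y_k\in\mathcal V$ such that
$$\Big\|\sum_{j=1}^kc_j\otimes u_jy_ju_j^*\Big\|\le C\sqrt k$$
for all contractions $c_1,\dots,c_k$ on any Hilbert space.
\end{Def}

\begin{lemma}
Let $E:\M\to\B$ be a faithful normal conditional expectation, and let
$\A\subset\B$ lie in the centralizer of a faithful normal state $\psi$ of
$\B$. Suppose that the elements of $\ker E$ that are dispersed by $\A$ span
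a $\sigma$-weakly dense subspace of $\ker E$. Then every injective von
Neumann algebra $\R$ with $\A\subset\R\subset\M$ is contained in $\B$.
\end{lemma}

\pf Represent $\M$ on the GNS space of $\psi\circ E$, with cyclic vector
$\Omega$ and modular conjugation $J$. A unitary $u\in\A$ lies in the
centralizer of $\psi\circ E$, so $uJuJ\,\Omega=\Omega$. Fix $x\in\R$ with
$\|x\|\le1$, and put
$$\chi(y)=\langle xJyJ\,\Omega,\Omega\rangle
=\langle x\Omega,Jy^*\Omega\rangle,\qquad y\in\M.$$
The map $\chi$ is conjugate linear and $\sigma$-weakly continuous.

Let $y$ be dispersed by $\A$, and let $k\ge1$. Choose $u_j$ and $y_j$ as in
Definition 2.1 for the neighborhood $\{y':|\chi(y')-\chi(y)|<1/k\}$. Set
$$Z=\sum_{j=1}^k(u_jxu_j^*)\,J(u_jy_ju_j^*)J
=\sum_{j=1}^k(u_jJu_jJ)\,xJy_jJ\,(u_jJu_jJ)^*.$$
The second expression gives $\langle Z\Omega,\Omega\rangle=\sum_j\chi(y_j)$.
In the first, $u_jxu_j^*\in\R$ and $J\M J\subset\R'$. We apply Lemma 2.1 and
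then conjugate by the antiunitary $J\otimes J$, which gives
$$\|Z\|\le\Big\|\sum_jJu_jxu_j^*J\otimes u_jy_ju_j^*\Big\|\le C\sqrt k.$$
Hence $k|\chi(y)|\le1+C\sqrt k$ for all $k$, and so $\chi(y)=0$. By density,
$\chi$ vanishes on $\ker E$.

The subspace $(\ker E)\Omega$ is dense in $(\B\Omega)^\perp$. By Takesaki's
theorem, $J$ leaves $\overline{\B\Omega}$ invariant, and hence also its
orthogonal complement. Since $\ker E$ is self-adjoint, it follows that
$x\Omega\in\overline{\B\Omega}$. Thus $x\Omega=E(x)\Omega$, and
$x=E(x)\in\B$.\qed

\begin{Col}
Under the hypotheses of Lemma 2.2, let $\N$ be $\sigma$-finite. Then every
injective von Neumann subalgebra of $\N\ot\M$ that contains $1\otimes\A$ is
contained in $\N\ot\B$.
\end{Col}

\pf Let $n\in\N$ be a contraction and let $y$ be dispersed by $\A$. Then
$n\otimes y$ is dispersed by $1\otimes\A$, as we see by using the elements
$n\otimes y_j$ and the contractions $c_j\otimes n$. These elements, with
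$y\in\ker E$, span a $\sigma$-weakly dense subspace of
$\ker(\mathrm{id}\otimes E)$. If $\theta$ is a faithful normal state of
$\N$, then $1\otimes\A$ lies in the centralizer of $\theta\otimes\psi$. So
Lemma 2.2 applies.\qed

We next recall the $q$-deformed algebras [9, 8, 17]. Let $H$ be a real
Hilbert space with a strongly continuous orthogonal group $U_t=G^{it}$. Let
$\HH$ be the completion of $H+iH$ for the inner product
$\langle 2(1+G^{-1})^{-1}\,\cdot\,,\cdot\rangle$. For $-1<q<1$, let
$\HH_q^{\otimes m}$ be the $m$-th tensor power with the inner product
$$\langle h_1\otimes\dots\otimes h_m,\,h_1'\otimes\dots\otimes h_m'\rangle
=\sum_{\pi\in S_m}q^{\mathrm{inv}(\pi)}\prod_i\langle h_i,h'_{\pi(i)}\rangle.$$
The Fock space is $\F=\bigoplus_{m\ge0}\HH_q^{\otimes m}$, with vacuum
$\Omega$. We write $P_m$ for the projection onto its $m$-th summand. The
creation operators $\ell(h)\xi=h\otimes\xi$ satisfy
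\begin{equation}
\ell(h)^*\ell(h')-q\,\ell(h')\ell(h)^*=\langle h',h\rangle 1 .
\end{equation}

The algebra $\Gamma_q(H,U)$ is generated by the field operators
$s(h)=\ell(h)+\ell(h)^*$ with $h\in H$. The vacuum is cyclic and separating,
and the modular group of the vacuum state acts on the field operators
through $U$. When $U$ is trivial, the vacuum state is a trace and the
algebra is $\Gamma_q(H)$. For $h_1,\dots,h_m\in H$ there is a unique element
$W(h_1\otimes\dots\otimes h_m)$ of the algebra that sends $\Omega$ to
$h_1\otimes\dots\otimes h_m$. We extend $W$ linearly. These \emph{Wick words}
span the $*$-algebra of polynomials in the field operators.

Let $K\subset H$ be a closed subspace of $U$-fixed vectors. Put
$L=H\ominus K$ and $\KK=K+iK$. Then $L$ is orthogonal to $\KK$ in $\HH$. The
algebra $\B=\{s(e):e\in K\}''$ lies in the centralizer of the vacuum state
and is canonically isomorphic to $\Gamma_q(K)$. We denote its trace by
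$\tau$. The vacuum-preserving expectation $E$ onto $\B$ annihilates every
Wick word whose letters lie in $K\cup L$ and include a letter from $L$.

We quote three standard facts, in which
$C_q=\prod_{i\ge1}(1-|q|^i)^{-1}$. The first is the Wick formula [8, 17].
The other two are due to Bo\.zejko [7].

\begin{lemma}
\begin{enumerate}[(1)]
\item $W(h_1\otimes\dots\otimes h_m)$ is a linear combination of products
$$\ell(h_{i_1})\cdots\ell(h_{i_k})\,\ell(h_{j_1})^*\cdots\ell(h_{j_l})^*,$$
where $(i_1,\dots,i_k,j_1,\dots,j_l)$ is a permutation of $(1,\dots,m)$.
\item Concatenation of tensors defines an operator
$\HH_q^{\otimes k}\otimes\F\to\F$ of norm at most $C_q^{1/2}$. In
particular, $\|\ell(h)\|^2\le C_q\|h\|^2$.
\item $\|W(\zeta)\|\le C_q^{3/2}(m+1)\|\zeta\|$ for every $\zeta$ in the
algebraic $m$-th tensor power of $\KK$.
\end{enumerate}
\end{lemma}

Finally, let $(\M,E_\D)=(\M_1,E_\D)*_\D(\M_2,E_\D)$ be an amalgamated free
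product with respect to faithful normal expectations; see [6]. Put
$\M_i^\circ=\M_i\cap\ker E_\D$. A \emph{reduced word} is a nonempty product
whose letters lie alternately in $\M_1^\circ$ and $\M_2^\circ$. The map
$E_\D$ vanishes on reduced words, and these words together with $\D$ span a
$\sigma$-weakly dense $*$-subalgebra. There is a faithful normal expectation
$E:\M\to\M_1$ that annihilates every reduced word containing a letter from
$\M_2^\circ$.

\section{Some Technical Lemmas}

The first lemma is the operator form of averaging over disjoint translates.

\begin{lemma}
Let $t_1,\dots,t_k$ be contractions with $\|t_i^*t_j\|\le1/k$ for $i\ne j$.
Then, for all contractions $T_j$ and $c_j$,
$$\Big\|\sum_jc_j\otimes t_jT_j\Big\|\le\sqrt{2k},\qquad
\Big\|\sum_jc_j\otimes T_jt_j^*\Big\|\le\sqrt{2k}.$$
\end{lemma}

\pf The first sum is the product of the row $(1\otimes t_j)_j$ and the
column $(c_j\otimes T_j)_j$. The squared norm of the row is
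$\|[t_i^*t_j]_{i,j}\|\le1+(k-1)/k\le2$. The column has norm at most
$\sqrt k$. The second estimate follows by taking adjoints.\qed

In Lemmas 3.2--3.4 and Corollary 3.1 we take $\M=\Gamma_q(H,U)$, with $K$,
$L$ and $\B$ as in Section 2. We use the convention $0^0=1$.

\begin{lemma}
For every $f\in L$ and $v\in\B$,
$$\|\ell(f)^*\,v\,\ell(f)\|\le
C_q^{7/2}\|f\|^2\sum_{m\ge0}(m+1)^2|q|^m\,\|P_mv\Omega\|.$$
\end{lemma}

\pf Let $V_k:\KK_q^{\otimes k}\otimes\F\to\F$ be concatenation, so that
$\|V_k\|\le C_q^{1/2}$. Let $\xi=e_1\otimes\dots\otimes e_k$ and
$\eta=e_1'\otimes\dots\otimes e_l'$ have their letters in $K$, and let $z$
be the rank one operator $\langle\,\cdot\,,\eta\rangle\xi$. Then
$$V_k(z\otimes1)V_l^*=
\ell(e_1)\cdots\ell(e_k)\,\ell(e_l')^*\cdots\ell(e_1')^*.$$

Suppose first that $v=W(\zeta)$, with $\zeta$ in the algebraic $m$-th tensor
power of $\KK$. By Lemma 2.3(1), there are finite rank operators
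$z_k:\KK_q^{\otimes(m-k)}\to\KK_q^{\otimes k}$ such that
$$v=\sum_{k=0}^mV_k(z_k\otimes1)V_{m-k}^*.$$
The $k$-th summand changes the degree by $2k-m$. Moreover,
$V_{m-k}^*\eta=\eta\otimes\Omega$ for $\eta\in\KK_q^{\otimes(m-k)}$. Hence
$z_k\eta=P_kv\eta$ for such $\eta$, and therefore $\|z_k\|\le\|v\|$.

Since $f\perp\KK$, relation (1) gives
$\ell(f)^*\ell(e)=q\,\ell(e)\ell(f)^*$ for $e\in\KK$. It follows that
$$\ell(f)^*V_k=q^kV_k(1\otimes\ell(f)^*),\qquad
V_l^*\ell(f)=q^l(1\otimes\ell(f))V_l^*.$$
Consequently
$$\ell(f)^*v\,\ell(f)=
q^m\sum_{k=0}^mV_k\big(z_k\otimes\ell(f)^*\ell(f)\big)V_{m-k}^*.$$
The norm of the right side is at most $|q|^m(m+1)C_q^2\|f\|^2\|v\|$. By
Lemma 2.3(3), the asserted inequality holds for this $v$. Summing over $m$,
we get it for every polynomial $v\in\B$.

A general $v\in\B$ is a strong limit of polynomials. The right side of the
inequality is continuous with respect to $\|v\Omega\|$, and the left side is
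strongly lower semicontinuous. So the inequality passes to the limit.\qed

If $K$ is infinite dimensional, a weakly null sequence need not go to high
degree. The next lemma supplies sequences that do.

\begin{lemma}
Every diffuse von Neumann subalgebra $\A\subset\B$ contains a sequence of
unitaries $u_n$ such that $\|P_m\,bu_nb'\Omega\|\to0$ for all $m\ge0$ and
all $b,b'\in\B$.
\end{lemma}

\pf Let $p\in\B$ be a projection, and let $\zeta$ be as in Lemma 2.3(3).
Since $\tau$ is a trace,
$|\langle p\Omega,\zeta\rangle|=|\tau(W(\zeta)^*p)|\le\|W(\zeta)\|\tau(p)$.
Hence
$$\|P_mp\Omega\|\le C_q^{3/2}(m+1)\tau(p).$$
Choose a partition of unity $p_1,\dots,p_n\in\A$ into projections of trace
$1/n$. The average of $\sum_m2^{-m}\|P_mu\Omega\|^2$ over the unitaries
$u=\sum_i\pm p_i$ is
$$\sum_m2^{-m}\sum_{i=1}^n\|P_mp_i\Omega\|^2
\le\frac{C_q^3}{n}\sum_m2^{-m}(m+1)^2.$$
Let $u_n$ be a choice of signs that does not exceed the average. Then
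$\|P_mu_n\Omega\|\to0$ for each $m$.

Left multiplication by a polynomial of degree $d$ changes degrees by at most
$d$. The same is true of right multiplication on $L^2(\B)$, because the
adjoint preserves degrees. So, for polynomials $b,b'\in\B$ of degree at most
$d$,
$$\|P_m\,bu_nb'\Omega\|\le\|b\|\,\|b'\|\sum_{i\le m+2d}\|P_iu_n\Omega\|
\longrightarrow0.$$
For general $b,b'$, take polynomials $b_0,b_0'$ and use the estimate
$$\|bu_nb'-b_0u_nb_0'\|_2\le\|b-b_0\|_2\|b'\|+\|b_0\|\,\|b'-b_0'\|_2,$$
which is uniform in $n$.\qed

Lemma 3.2 and dominated convergence now give the almost orthogonality of
translates.

\begin{Col}
The unitaries of Lemma 3.3 satisfy
$\|\ell(f)^*\,bu_nb'\,\ell(f)\|\to0$ for all $f\in L$ and $b,b'\in\B$.
\end{Col}

\begin{lemma}
Let $y=W(h_1\otimes\dots\otimes h_m)$, where every $h_i$ lies in $K\cup L$
and at least one lies in $L$. Then $y$ is a finite sum of operators of the
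forms $tT$ and $Tt^*$, where $T\in\mathbb B(\F)$ and $t=b\,\ell(f)$ for some
$b\in\B$ and $f\in L$.
\end{lemma}

\pf Let $\mathcal I_d$ be the linear span of the operators
$\ell(e_1)\cdots\ell(e_r)\ell(f)T$, where $0\le r\le d$, $e_i\in K$,
$f\in L$ and $T\in\mathbb B(\F)$. Consider one of the products in Lemma
2.3(1). If one of its creation operators comes from $L$, the leftmost such
operator shows that the product lies in $\mathcal I_m$. Otherwise one of its
annihilation operators comes from $L$, and the rightmost such operator shows
that the product lies in $\mathcal I_m^*$.

It remains to prove that $\mathcal I_d\subset\mathrm{span}(\B\,\mathcal I_0)$
for all $d$. For $e\in K$, relation (1) gives
\begin{align*}
\ell(e)^*\ell(e_1)\cdots\ell(e_r)\ell(f)
={}&\sum_{i=1}^rq^{i-1}\langle e_i,e\rangle\,
\ell(e_1)\cdots\widehat{\ell(e_i)}\cdots\ell(e_r)\ell(f)\\
&+q^{r+1}\ell(e_1)\cdots\ell(e_r)\ell(f)\ell(e)^*,
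\end{align*}
where the hat marks an omitted factor. Thus
$\ell(e)^*\mathcal I_d\subset\mathcal I_d$. Since $\ell(e)=s(e)-\ell(e)^*$,
we get $\mathcal I_{d+1}\subset\mathrm{span}(\B\,\mathcal I_d)$. The claim
follows by induction.\qed

For an amalgamated free product, a projection plays the role of $\ell(f)$.
Fix a faithful normal state $\theta$ of $\D$, and represent
$\M=\M_1*_\D\M_2$ on the GNS space of $\theta\circ E_\D$, with cyclic vector
$\Omega$. Let $p$ be the projection onto the closed span of the vectors
$w\Omega$, where $w$ is a reduced word that begins in $\M_2^\circ$.

\begin{lemma}
The projection $p$ commutes with $\D$, and $pbp=E_\D(b)p$ for all
$b\in\M_1$. If $w$ is a reduced word that begins and ends in $\M_2^\circ$,
then $w=pw+(1-p)wp$.
\end{lemma}

\pf By freeness, the range of $1-p$ is the closed span of $\D\Omega$ and the
vectors $w'\Omega$, where $w'$ is a reduced word that begins in
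$\M_1^\circ$. The algebra $\D$ leaves the range of $p$ invariant, and
$\M_1^\circ$ maps it into the range of $1-p$. This proves the first two
assertions. For $d\in\D$ and $w'$ as above, both $wd$ and $ww'$ are reduced
words that begin in $\M_2^\circ$. Hence $(1-p)w(1-p)=0$, which is the last
assertion.\qed

\section{Injective Subalgebras of $q$-Gaussian Algebras and Free Products}

\begin{Th}
Let $\A\subset\B\subset\M$ be as in case (a) or case (b) of the
Introduction, and let $\N$ be a $\sigma$-finite von Neumann algebra. If $\R$
is an injective von Neumann subalgebra of $\N\ot\M$ that contains
$1\otimes\A$, then $\R\subset\N\ot\B$.
\end{Th}

In both cases $\A$ lies in the centralizer of a faithful normal state of
$\B$. By Corollary 2.1, the theorem therefore follows from the next two
propositions.

\begin{Prop}
In case (a), the elements of $\ker E$ that are dispersed by $\A$ span a
$\sigma$-weakly dense subspace of $\ker E$.
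\end{Prop}

\begin{Prop}
The same conclusion holds in case (b).
\end{Prop}

\noindent{\bf Proof of Proposition 4.1: }The normal map $\mathrm{id}-E$
sends polynomials into the span of the Wick words of Lemma 3.4. So these
words span a $\sigma$-weakly dense subspace of $\ker E$, and it suffices to
show that each such word $y$ is dispersed. By Lemma 3.4 we can write
$$y=\sum_{r=1}^R\big(t_rT_r+T_r't_r^*\big),\qquad t_r=b_r\ell(f_r),$$
with $b_r\in\B$ and $f_r\in L$. After rescaling, we may assume that
$\|t_r\|\le1$.

Fix $k$. We choose unitaries $u_1,\dots,u_k\in\A$ one after another from the
sequence in Lemma 3.3. By Corollary 3.1, we can arrange that
$$\|(u_it_r)^*(u_jt_r)\|
=\|\ell(f_r)^*\,(b_r^*u_i^*)\,u_j\,b_r\,\ell(f_r)\|\le\frac1k$$
for all $i<j$ and all $r$. Taking adjoints gives the same bound for $i>j$.
Now
$$u_jyu_j^*=\sum_{r=1}^R\Big((u_jt_r)(T_ru_j^*)+(u_jT_r')(u_jt_r)^*\Big).$$
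Applying Lemma 3.1 for each $r$, we obtain, for all contractions $c_j$,
$$\Big\|\sum_{j=1}^kc_j\otimes u_jyu_j^*\Big\|
\le\sqrt{2k}\,\sum_{r=1}^R\big(\|T_r\|+\|T_r'\|\big).$$
The last sum does not depend on $k$. Thus Definition 2.1 holds with
$y_j=y$.\qed

\noindent{\bf Proof of Proposition 4.2: }Consider the elements $y=bwb'$,
where $b,b'\in\M_1$ are contractions and $w$ is a reduced word of norm at
most one that begins and ends in $\M_2^\circ$. They lie in $\ker E$, and
their span contains every reduced word that has a letter from $\M_2^\circ$.
Hence this span is $\sigma$-weakly dense in $\ker E$. We show that each such
$y$ is dispersed.

Fix $k$ and a $\sigma$-weak neighborhood $\mathcal V$ of $y$. We choose
unitaries $u_j\in\A$ and projections $e_j\in\D$ by induction on $j$. Given
$u_1,\dots,u_{j-1}$, use the net $(u_\iota)$ from (b) to define
$$h_\iota=\sum_{i<j}\ \sum_{c\in\{b,\,b'^*\}}
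\big|E_\D(c^*u_i^*u_\iota c)\big|^2,\qquad
e_\iota=1_{[0,k^{-2}]}(h_\iota)\in\D.$$
The bounded net $h_\iota$ tends to $0$ weakly, and
$1-e_\iota\le k^2h_\iota$. So $e_\iota\to1$ strongly. Choose $\iota$ with
$be_\iota we_\iota b'\in\mathcal V$, and put
$$u_j=u_\iota,\qquad e_j=e_\iota,\qquad y_j=be_jwe_jb'.$$
Since $\|e_\iota h_\iota e_\iota\|\le k^{-2}$, we have
\begin{equation}
\|E_\D(c^*u_i^*u_jc)\,e_j\|\le\frac1k
\qquad\text{for } i<j\text{ and } c\in\{b,b'^*\}.
\end{equation}

Set $t_j=u_jbe_jp$ and $t_j'=u_jb'^*e_jp$. By Lemma 3.5,
$$t_i^*t_j=e_iE_\D(b^*u_i^*u_jb)e_j\,p,$$
and the same formula holds for $t_i'^*t_j'$ with $b'^*$ in place of $b$. By
(2), both families satisfy the hypothesis of Lemma 3.1. The last assertion
of Lemma 3.5 gives
$$u_jy_ju_j^*=t_j\,\big(we_jb'u_j^*\big)
+\big(u_jbe_j(1-p)w\big)\,t_j'^*.$$
Therefore $\|\sum_jc_j\otimes u_jy_ju_j^*\|\le2\sqrt{2k}$ for all
contractions $c_j$.\qed

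We now derive the results announced in the Introduction.

\begin{Col}
Let $-1<q<1$.
\begin{enumerate}[(1)]
\item Let $K\subset H$ be any closed subspace. An injective von Neumann
subalgebra of $\Gamma_q(H)$ whose intersection with $\Gamma_q(K)$ is diffuse
is contained in $\Gamma_q(K)$.
\item For every nonzero $e\in H$, the algebra $\{s(e)\}''$ is maximal
injective in $\Gamma_q(H)$. It is the only maximal injective subalgebra that
contains a given diffuse subalgebra of $\{s(e)\}''$.
\item If $e\ne0$ is fixed by $U$, then (2) also holds in $\Gamma_q(H,U)$.
\end{enumerate}
\end{Col}

\pf Apply Theorem 4.1(a) with $\N=\mathbb C$. For (1), take $\A$ to be the
intersection. For (2) and (3), take $K=\mathbb Re$. The algebra
$\{s(e)\}''$ is abelian, and it is diffuse because the distribution of
$s(e)$ has a density [8].\qed

The algebras in (3) are the generator masas studied in [4].

\begin{Col}
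Let $\M=(\M_1,\varphi_1)*(\M_2,\varphi_2)$ be a free product with respect to
faithful normal states. Let $\M_0\subset\M_1$ be a diffuse subalgebra that
is the range of a faithful normal conditional expectation $E_0$ on $\M_1$.
Then every injective von Neumann subalgebra of $\M$ that contains $\M_0$ is
contained in $\M_1$. In particular, if $\M_1$ is diffuse and injective, then
it is maximal injective in $\M$.
\end{Col}

\pf Every diffuse $\sigma$-finite von Neumann algebra has a faithful normal
state with diffuse centralizer [19, Lemma 2.1]. Let $\psi_0$ be such a state
on $\M_0$, and let $\A$ be its centralizer. Then $\A$ lies in the
centralizer of $\psi_0\circ E_0$. It also contains a Haar unitary, whose
powers tend to $0$ $\sigma$-weakly. So Theorem 4.1(b) applies with
$\D=\N=\mathbb C$.\qed

\begin{Col}
Let $\A_i\subset\B_i\subset\M_i$ be a finite or infinite sequence of
inclusions as in Theorem 4.1, with expectations $E_i:\M_i\to\B_i$. Let
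$\varphi_i$ be faithful normal states of $\M_i$ with
$\varphi_i\circ E_i=\varphi_i$. Put
$$\M=\bigotimes_i(\M_i,\varphi_i),\qquad\B=\bigotimes_i(\B_i,\varphi_i).$$
Then every injective von Neumann subalgebra $\R\subset\M$ that contains all
the $\A_i$ is contained in $\B$.
\end{Col}

\pf Write $\M=\N_i\ot\M_i$, where $\N_i$ is the tensor product of the other
legs. By Theorem 4.1, each $x\in\R$ is fixed by $\mathrm{id}\otimes E_i$.
Let $\Omega$ be the vector of the product state, and let $p_i$ be the
projection that implements $\mathrm{id}\otimes E_i$. On finite elementary
tensors, the products $p_1\cdots p_n$ eventually agree with the projection
onto $\overline{\B\Omega}$. So they converge strongly to that projection.
Hence $x\Omega\in\overline{\B\Omega}$, and $x\in\B$.\qed

For free group factors with their traces and generator masas, Corollary 4.3
contains the theorem of [24]. Changing the states gives examples of type III.

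\begin{Col}
For every $0\le\lambda\le1$, there is a factor $\M$ of type III$_\lambda$
with separable predual that has an abelian maximal injective subalgebra. In
particular, some self-adjoint element of $\M$ lies in no injective subfactor
of $\M$.
\end{Col}

\pf By [2], there are faithful diagonal states $\omega_i$ on
$M_2(\mathbb C)$ such that $\bigotimes_i(M_2(\mathbb C),\omega_i)$ is of
type III$_\lambda$. Let $\B_0$ be the first free component of
$L(F_2)=L(\mathbb Z)*L(\mathbb Z)$. Choose a projection of trace $1/2$ in
$\B_0$, and use it to write $L(F_2)=M_2(\mathbb C)\otimes\mathcal P$, where
$\mathcal P$ is a II$_1$ factor and the diagonal matrices lie in $\B_0$.

The density of $\varphi_i=\omega_i\otimes\tau$ with respect to the trace
lies in $\B_0$. So $\varphi_i$ is preserved by the expectation onto $\B_0$.
The factor $\M=\bigotimes_i(L(F_2),\varphi_i)$ is the tensor product of
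$\bigotimes_i(M_2(\mathbb C),\omega_i)$ with a II$_1$ factor, and hence it
is of type III$_\lambda$.

By Corollary 4.3, the abelian algebra $\B=\bigotimes_i(\B_0,\varphi_i)$ is
maximal injective in $\M$. It is generated by one self-adjoint element. The
only injective subalgebra that contains this element is $\B$, which is not a
factor.\qed

Maximal injective subalgebras of type III factors that are not abelian can
already be obtained from the splitting theorem of Ge and Kadison [16]. We do
not know of earlier abelian examples.

\medskip
\noindent{\bf Remark: }No expectation onto $\R$ is assumed above, but the
expectation onto $\M_0$ in Corollary 4.2 cannot be omitted. Suppose that
$\M_1$ contains a type I$_\infty$ subfactor $\mathcal S$ and that
$\M_2\neq\mathbb C$. Since $\M=\mathcal S\ot(\mathcal S'\cap\M)$ and
$\M\ne\M_1$, there is a self-adjoint $h\in\mathcal S'\cap\M$ outside
$\M_1$. The algebra generated by $\mathcal S$ and $h$ is injective and is
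not contained in $\M_1$. Yet it contains every diffuse abelian subalgebra of
$\mathcal S$.

\medskip
\noindent{\bf Remark: }Theorem 4.1 does not treat subspaces $K$ on which $U$
acts nontrivially when $q\ne0$, nor the relatively injective subalgebras
considered in [6]. It also does not decide whether an arbitrary diffuse
injective subalgebra of $\Gamma_q(H)$ has a unique maximal injective
extension.

\bigskip
\noindent{\bf REFERENCES}

\begin{enumerate}[1.]
\item ``Tensor products of maximal injective subalgebras,'' arXiv:2612.12866.

\item H. Araki and E. J. Woods, ``A classification of factors,'' Publ. Res.
Inst. Math. Sci. 4 (1968), 51--130.

\item J. F. Ariza Mej\'ia, I. Chifan, A. Fern\'andez Quero and A. Ioana,
``Amenable absorption in von Neumann algebras of hyperbolic groups,''
arXiv:2606.10105.

\item P. Bikram and K. Mukherjee, ``Generator masas in $q$-deformed
Araki--Woods von Neumann algebras and factoriality,'' J. Funct. Anal. 273
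(2017), 1443--1478.

\item R. Boutonnet and A. Carderi, ``Maximal amenable von Neumann
subalgebras arising from maximal amenable subgroups,'' Geom. Funct. Anal. 25
(2015), 1688--1705.

\item R. Boutonnet and C. Houdayer, ``Amenable absorption in amalgamated
free product von Neumann algebras,'' Kyoto J. Math. 58 (2018), 583--593.

\item M. Bo\.zejko, ``Ultracontractivity and strong Sobolev inequality for
$q$-Ornstein--Uhlenbeck semigroup $(-1<q<1)$,'' Infin. Dimens. Anal. Quantum
Probab. Relat. Top. 2 (1999), 203--220.

\item M. Bo\.zejko, B. K\"ummerer and R. Speicher, ``$q$-Gaussian processes:
non-commutative and classical aspects,'' Comm. Math. Phys. 185 (1997),
129--154.

\item M. Bo\.zejko and R. Speicher, ``An example of a generalized Brownian
motion,'' Comm. Math. Phys. 137 (1991), 519--531.

\item N. Brown and N. Ozawa, ``$C^*$-algebras and finite-dimensional
approximations,'' Graduate Studies in Mathematics 88, Amer. Math. Soc.,
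2008.

\item J. Cameron, J. Fang, M. Ravichandran and S. White, ``The radial masa
in a free group factor is maximal injective,'' J. London Math. Soc. 82
(2010), 787--809.

\item M. Caspers, ``On the isomorphism class of $q$-Gaussian $W^*$-algebras
for infinite variables,'' C. R. Math. Acad. Sci. Paris 361 (2023),
1711--1716.

\item A. Connes, ``Classification of injective factors,'' Ann. of Math. 104
(1976), 73--115.

\item E. Effros and C. Lance, ``Tensor products of operator algebras,''
Adv. Math. 25 (1977), 1--34.

\item L. Ge, ``On maximal injective subalgebras of factors,'' Adv. Math. 118
(1996), 34--70.

\item L. Ge and R. Kadison, ``On tensor products of von Neumann algebras,''
Invent. Math. 123 (1996), 453--466.

\item F. Hiai, ``$q$-deformed Araki--Woods algebras,'' in Operator Algebras
and Mathematical Physics, Theta, Bucharest, 2003, 169--202.

\item C. Houdayer, ``Gamma stability in free product von Neumann algebras,''
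Comm. Math. Phys. 336 (2015), 831--851.

\item C. Houdayer and Y. Ueda, ``Asymptotic structure of free product von
Neumann algebras,'' Math. Proc. Cambridge Philos. Soc. 161 (2016), 489--516.

\item N. Ozawa, ``A remark on amenable von Neumann subalgebras in a tracial
free product,'' Proc. Japan Acad. Ser. A 91 (2015), 104.

\item S. Parekh, K. Shimada and C. Wen, ``Maximal amenability of the
generator subalgebra in $q$-Gaussian von Neumann algebras,'' J. Operator
Theory 80 (2018), 125--152.

\item S. Popa, ``Maximal injective subalgebras in factors associated with
free groups,'' Adv. Math. 50 (1983), 27--48.

\item R. Powers, ``Simplicity of the $C^*$-algebra associated with the free
group on two generators,'' Duke Math. J. 42 (1975), 151--156.

\item J. Shen, ``Maximal injective subalgebras of tensor products of free
group factors,'' arXiv:math/0508305.

\item M. Takesaki, ``Theory of operator algebras II,'' Springer-Verlag,
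Berlin, 2003.
\end{enumerate}

\end{document}
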